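\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Schw}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bs}{\backslash}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
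\newtheorem{definition}[proposition]{Definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title{Global zeta integrals on regular prehomogeneous vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a regular prehomogeneous vector space under a reductive group over a number field. Its global zeta integral diverges when the connected stabilizer of a rational point of the open orbit has a split central torus. We define the zeta integral in all cases by means of weighted orbital integrals. For every Schwartz--Bruhat function, we prove that it has a meromorphic continuation, finitely many polar hyperplanes and a functional equation. This extends to all such spaces the corrected functional equation found by Shintani and Yukie for binary quadratic forms. We also prove the continuation and the functional equation for twists by cusp forms of finite Archimedean multiplicity, hence for all cusp forms when the open orbit is real spherical. The same method gives the Archimedean functional equation of W.-W.\ Li with finite multiplicity in place of sphericity.
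\end{abstract}

{\scriptsize
\begin{tabular}{ll}
\textbf{MSC (2020)} & 11S90; 11M41, 11F70, 11F72 \\
\textbf{Keywords} & Zeta integrals, prehomogeneous vector spaces, weighted orbital integrals, Capelli operators
\end{tabular}}

\tableofcontents

\section{Introduction}

\subsection{Main results}
The zeta functions of Sato and Shintani are Mellin transforms of theta series. This article proves their functional equation for every regular prehomogeneous vector space with reductive group, and for twists by cusp forms of finite multiplicity. We work over $\Q$; restriction of scalars reduces any number field to this case.

Let a connected reductive group $G$ act on the right of a vector space $X$ through $\rho$, with an affine open orbit $X^+$. Let $\Lambda$ be the lattice of eigencharacters of relative invariants. For $\lambda\in\Lambda_\CC$, an automorphic form $\varphi$ and $\xi\in\Schw(X(\A))$, the classical zeta integral is
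\begin{equation}\label{eq:classical}
\int_{G(\Q)\bs G(\A)}\varphi(g)|g|^\lambda\,\Theta_\xi(g)\dd g,\qquad
\Theta_\xi(g):=|\det\rho(g)|^{1/2}\sum_{x\in X^+(\Q)}\xi(xg).
\end{equation}

Take first $\varphi=1$. For $x\in X^+(\Q)$, let $H_x$ be the stabilizer and $A_x$ the maximal split torus in the center of $H_x^\circ$. If $A_x\ne1$, the orbit of $x$ enters \eqref{eq:classical} with infinite volume. We replace the divergent integral over $A_x(\R)^\circ$ by the volume of an explicit polytope, which is a polynomial in a truncation parameter $t$. The result is a polynomial $Z(\varphi,\xi,\lambda;t)$ in $t$ (Definition \ref{def:zeta}). It equals \eqref{eq:classical} when all $A_x$ are trivial.

The same construction applies to cusp forms, and to forms that are cuspidal along some simple factors of $G$ and constant along the others. Our only further assumption is that the representation $\pi$ of $G(\R)$ generated by $\varphi$ has finite multiplicity on $X^+$ (Hypothesis \ref{hyp:FM}). This holds for every $X$ if $\varphi=1$, and for every $\varphi$ if $X^+$ is real spherical.

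\begin{description}
\item[Convergence (Theorem \ref{thm:conv})] $Z(\varphi,\xi,\lambda;t)$ converges for $\Re\lambda\gg0$. Up to $o(1)$ as $t\to\infty$, it is the integral \eqref{eq:classical} truncated at height $t$.
\item[Meromorphic continuation (Theorem \ref{thm:main})] After multiplication by a fixed nonzero polynomial in $\lambda$, it extends to an entire function. For $\varphi=1$ this polynomial is an explicit product of translates of Sato's $b$-function.
\item[Functional equation (Theorem \ref{thm:main})] Let $\check Z$ be the integral of the dual space and $\FF$ the Fourier transform. For every $\xi$,
\[ Z(\varphi,\xi,\lambda;t)=\check Z(\varphi,\FF\xi,\lambda;t). \]
\end{description}

We also prove the local functional equation over $\R$ for every representation of finite multiplicity on $X^+$ (Theorem \ref{thm:local}). Its $\gamma$-factor governs a Dirichlet series of periods of $\pi$ (Corollary \ref{cor:dirichlet}).

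We do not treat Eisenstein series or partial Fourier transforms, and we do not compute residues. When some $A_x\neq1$, the theorems concern the weighted sum over all rational orbits. We make no claim about the continuation of its separate terms.

\subsection{Background}
There are two lines of earlier work.
\begin{enumerate}
\item \emph{Sato--Shintani theory}. For $\varphi=1$, the continuation and functional equation are due to Sato--Shintani \cite{SS74} and F.\ Sato \cite{Sa82} when all $A_x$ are trivial. The convergence is due to Saito \cite{Sai03}. Finis and Lapid \cite{FL24} proved a sharper and more general convergence theorem, after discarding the points which they call isotropic. They do not address the functional equation.

In the presence of such points, functional equations with correction terms were known for individual spaces. The basic one is the space of binary quadratic forms \cite{Sh75,Yu92}; see also \cite{Yu02} for pairs of binary Hermitian forms. Spaces of this kind occur in the unipotent terms of the trace formula \cite{Ho14}. General regularizations of theta integrals and periods are given in \cite{Le01,Sak16,Zy22}. As far as we know, they do not yield a functional equation for the integral over the open orbit.

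\item \emph{Automorphic coefficients}. The model is Godement--Jacquet theory. F.\ Sato \cite{Sa94,Sa06} and Suzuki--Wakatsuki \cite{SW20} obtained functional equations for further classes of spaces and forms. Following Sakellaridis \cite{Sak12}, Li proposed a general global theory in \cite[\S8.4]{LiLNM}. He proved the Archimedean functional equation for absolutely spherical $X^+$ in \cite{Li19}, and for certain torsors over spherical spaces in \cite{Li20}. His proofs use holonomic $\mathcal D$-modules and Knop's Harish-Chandra isomorphism. Both papers name global applications as their long-term goal. For Shintani's zeta function twisted by Eisenstein series, see \cite{LT26}.
\end{enumerate}

\subsection{About the proofs}
The convergence rests on an estimate over Siegel sets, in which rational points are sorted by their weights. This idea goes back to Yukie and is developed in \cite{FL24}. We give a short proof of the version we need. The cutoff and the polytopes are modeled on those of Arthur \cite{Ar78}.

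The functional equation takes three steps.
\begin{enumerate}
\item Suppose that $\xi$ and $\FF\xi$ both vanish on the boundary of the open orbit, as in \cite{SS74}. The truncated integrals of the two spaces are then one entire function of $\lambda$. Its asymptotics in $t$ are known on two disjoint tubes. The three-lines theorem carries them across the gap.
\item There is a Capelli operator $C$, commuting with $G(\R)$, which sends every test function to one of this kind.
\item The zeta distribution is killed by a polynomial in $C$ with nonzero constant term. For this we show that the weighted periods, as functions on $X^+(\R)$, lie in a finite-dimensional module over the invariant differential operators.
\end{enumerate}
Capelli operators play a related role in \cite{SS74,Li19}. Here their invertibility follows from the principal symbol alone, which is why sphericity is not needed.

\subsection{Organization of this article}
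The geometric and automorphic data are set up in \S\ref{sec:PVS}, and the theorems are stated in \S\ref{sec:des}. Convergence is proved in \S\ref{sec:conv}. Step 3 is carried out in \S\ref{sec:diff}, and the functional equations are proved in \S\ref{sec:FE}.

\subsection{Conventions}
\paragraph*{Groups}
Characters are written additively. For $\mu=\sum\mu_i\chi_i\in\mathbf X^*(G)\otimes\CC$ put $|g|^\mu:=\prod|\chi_i(g)|^{\mu_i}$. For a split torus $A$, put $\fa:=\operatorname{Lie}A(\R)$ and $A^\infty:=e^{\fa}$. Fix a minimal parabolic subgroup and a maximal split torus $A_0$ in it. Let $A_G$ be the split center of $G$. For a real number $a$, put $a_\pm:=\max(\pm a,0)$.

\paragraph*{Norms}
On a closed subvariety of an affine space, the norm of an adelic point is $\|z\|:=\prod_{p\le\infty}\max(1,|z_1|_p,|z_2|_p,\dots)$. Put $\sigma(g):=1+\log\|g\|$ on $G(\A)$. The letter $N$ denotes a fixed exponent, which may change from line to line. A morphism $F$ satisfies $\|F(z)\|\ll\|z\|^N$. A Schwartz--Bruhat function is $O(\|z\|^{-B})$ for every $B$. On a unipotent group, $\|u\|^{-N}$ is integrable for large $N$.

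We also use the height $\mathrm{ht}(v):=\prod_p|v|_p$ of adelic translates of nonzero rational vectors, with the Euclidean norm at $\infty$ and the maximum norm elsewhere. In a representation of $G$ it satisfies $\mathrm{ht}(gv)\gg\|g\|^{-N}\mathrm{ht}(v)$. See \cite[I.2]{MW95} for these facts.

\paragraph*{Reduction theory}
Let $M\supset A_0$ be a Levi subgroup. Let $\fa_0^{M,+}$ be its closed dominant chamber and $\Sigma_M$ the sum of its positive roots, with multiplicities. There is a compact set $\mathcal K\subset M(\A)$ such that the elements $e^Yc$, with $Y\in\fa_0^{M,+}$ and $c\in\mathcal K$, meet every coset of $M(\Q)$. For a split central torus $A\subset M$ and $F\ge0$,
\begin{equation}\label{eq:siegel}
\int_{M(\Q)A^\infty\bs M(\A)}F\ll\int_{\fa_0^{M,+}/\fa}e^{-\Sigma_M(Y)}\sup_{c\in\mathcal K}F(e^Yc)\dd Y.
\end{equation}

\paragraph*{Analysis}
A vertical strip in $\Lambda_\CC$ is a set on which $\Re\lambda$ ranges over a compact set. As in \cite{Li19}, an SAF representation is a Casselman--Wallach representation \cite{BK14}, and $\pi^\vee$ is the continuous dual of $\pi$.

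\section{Prehomogeneous vector spaces}\label{sec:PVS}

\subsection{Relative invariants and regularity}

\begin{hypothesis}\label{hyp:PVS}
The group $G$ is connected reductive. It acts on the right of $X\ne0$ through $\rho:G\to\GL(X)$ and has an affine open orbit $X^+$. Equivalently, $(G,\rho,X)$ is a regular reductive prehomogeneous vector space.
\end{hypothesis}

We use the following standard facts; see \cite[Chapter 2]{Ki03} and \cite[\S2]{Li20}.
\begin{itemize}
\item The stabilizers $H_x$, $x\in X^+$, are reductive. The boundary $\partial X:=X\smallsetminus X^+$ is the zero set of $f:=f_1\cdots f_r$, where the $f_i$ are the basic relative invariants. Their eigencharacters $\omega_i$ form a basis of $\Lambda$. Put $\theta:=\sum\omega_i$ and $d:=\deg f$. The element $\delta:=\frac12\det\rho$ lies in $\Lambda_\Q$.
\item The dual $(G,\check\rho,\check X)$ satisfies Hypothesis \ref{hyp:PVS}, with basic eigencharacters $-\omega_i$. Its boundary is defined by a polynomial $\check f$ of eigencharacter $-\theta$ and degree $d$.
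\item For some $\mu=\sum\mu_i\omega_i\in\Lambda$, the map $\sum\mu_i\,\mathrm df_i/f_i$ is a $G$-isomorphism $X^+\to\check X^+$.
\end{itemize}
We write $|f|^\mu:=\prod|f_i|^{\mu_i}$. Likewise $|\check f|^\mu$ has eigencharacter $|g|^\mu$. The $b$-function is the polynomial defined by $\check f(\partial)f^{\mu+\theta}=b(\mu)f^\mu$. By a theorem of M.\ Sato \cite{Sa90}, it is a product of affine-linear forms. Its homogeneous part of degree $d$ is
\begin{equation}\label{eq:b0}
b_0(\mu)=f\cdot\check f\Bigl(\sum\mu_i\,\mathrm df_i/f_i\Bigr),
\end{equation}
a constant on $X^+$. By the third fact, the polynomial $b_0$ is nonzero.

Let $G$ act on Schwartz--Bruhat functions by $(g\xi)(x):=|g|^\delta\xi(xg)$, and similarly on $\check X$ with $-\delta$. The Fourier transform $\FF$ is then equivariant. We normalize it so that the Poisson formula holds.

\subsection{Degrees of parabolic subgroups}\label{sec:deg}
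For a simple root $\alpha$, let $P_\alpha$ be the standard maximal parabolic subgroup, with nilradical $\fu_\alpha$. Let $\varpi_\alpha$ be the sum of the roots in $\fu_\alpha$. Let $V_\alpha$ be the subrepresentation of $\bigwedge\fg$ generated by the line $\bigwedge^{\max}\fu_\alpha$. Every weight $\mu\ne\varpi_\alpha$ of $V_\alpha$ is $\varpi_\alpha-\alpha$ minus a nonnegative combination of simple roots.

A maximal parabolic $\Q$-subgroup $Q$ of type $\alpha$ is the stabilizer of a rational line $\Q v_Q\subset V_\alpha$. It acts on this line by a character $\varpi_Q$. Put
\[ \deg_Q(g):=-\log\mathrm{ht}(g^{-1}v_Q). \]
Then $\deg_Q(pg)=\log|\varpi_Q(p)|+\deg_Q(g)$ for $p\in Q(\A)$. Left translation by $G(\Q)$ permutes the functions $\deg_Q$ of a given type. If $v_Q$ has a nonzero component of weight $\mu$, the product formula gives
\begin{equation}\label{eq:degbound}
\deg_Q(e^Yg)\le\mu(Y)+O(\sigma(g)),\qquad Y\in\fa_0,
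\end{equation}
uniformly in $Q$.

\subsection{Automorphic coefficients}

\begin{hypothesis}\label{hyp:phi}
We are given an automorphic form $\varphi$ on $G(\A)$ and a connected normal $\Q$-subgroup $G'$ containing the connected center of $G$, such that
\begin{enumerate}
\item[(i)] $\varphi$ is invariant under $A_G^\infty$ and $G'_{\mathrm{der}}(\R)^\circ$;
\item[(ii)] the constant terms of $\varphi$ vanish along all proper parabolic subgroups containing $G'$.
\end{enumerate}
\end{hypothesis}

The two main cases are $\varphi=1$ with $G'=G$, and $\varphi$ cuspidal with $G'$ the connected center. Let $\pi$ be the SAF representation of $G(\R)$ generated by $\varphi$. By the Casselman--Wallach theorem it is realized in functions on $G(\Q)\bs G(\A)$.

\begin{hypothesis}\label{hyp:FM}
For each $x\in X^+(\R)$, the space $(\pi^\vee)^{\fh_x}$ is finite-dimensional, where $\fh_x:=\operatorname{Lie}H_x(\R)$.
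\end{hypothesis}

This is automatic if $\pi$ is finite-dimensional. By \cite[Theorem A]{KO13}, it holds for all $\pi$ if $X^+$ is real spherical, that is, if a minimal parabolic $\R$-subgroup has an open orbit. For the same reason it holds if $\pi$ is trivial on a normal subgroup $G_1$ and $G_1H_x\bs G$ is real spherical.

Write $\fa_0=\fa'\oplus\fa''$, where $\fa'$ comes from $G'$ and $\fa''$ from the other simple factors. Write $Y=Y'+Y''$ accordingly. Put
\[ \nu(g):=1+\sup_{Q\supset G'}e^{\deg_Q(g)}, \]
where $Q$ is maximal parabolic and an empty supremum is $0$. This function is left invariant under $G(\Q)$ and $G'(\A)$, and $\nu(gg')\gg\nu(g)\|g'\|^{-N}$. For $Y''$ dominant and $c$ in a compact set, \eqref{eq:degbound} and the choice $Q=P_\alpha$ give
\begin{equation}\label{eq:nu}
e^{\epsilon|Y''|}\ll\nu(e^Yc)\ll e^{N|Y''|}\qquad\text{for some }\epsilon>0.
\end{equation}

\begin{lemma}\label{lem:decay}
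For every $B$ there is a continuous seminorm $p$ on $\pi$ such that $|v(g)|\le p(v)\nu(g)^{-B}$ for all $v\in\pi$ and $g\in G(\A)$.
\end{lemma}
\begin{proof}
By (i), $\varphi(e^Yc)=\varphi(e^{Y''}c)$. By (ii) and the approximation of automorphic forms by their constant terms \cite[I.2.10]{MW95}, this is $O(e^{-B|Y''|})$ for every $B$ when $Y$ is dominant. So $\varphi\ll\nu^{-B}$ by \eqref{eq:nu}. The map $\Xi\mapsto\pi(\Xi)\varphi$ from the Schwartz algebra of $G(\R)$ to $\pi$ is surjective \cite{BK14}, hence open. The inequality $\nu(gg')\gg\nu(g)\|g'\|^{-N}$ now gives the assertion.
\end{proof}

\subsection{Split tori in the stabilizers}
For $x\in X^+(\Q)$, let $A_x$ be the maximal split torus of $Z(H_x^\circ)\cap G'$. Put
\[ \mathcal A:=\{A_x:A_x\subset A_0\},\qquad X_A:=\{x\in X^+(\Q):A_x=A\}. \]
For $A\in\mathcal A$ we always write $M:=Z_G(A)$, and $X^A$ for the space of $A$-fixed vectors. If $x\in X_A$, then $H_x^\circ\subset M$. Note that $\Lambda$ vanishes on $\fa$ and that $A^\infty$ acts trivially on $\pi$. Since $X^+\simeq\check X^+$, the dual space has the same set $\mathcal A$, and Hypothesis \ref{hyp:FM} is the same for it.

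\begin{lemma}\label{lem:tori}
The set $\mathcal A$ is finite. For $A\in\mathcal A$, the variety $X^A\cap X^+$ is a single $M$-orbit, and its real points form finitely many $M(\R)$-orbits.
\end{lemma}
\begin{proof}
Let $x\in X_A$. The split center $A_M\subset A_0$ of $M$ centralizes $H_x^\circ$. Hence $A$ is the identity component of the stabilizer of $x$ in $A_M\cap G'$. This depends only on $M$ and on the set of $A_0$-weights occurring in $x$, which proves finiteness.

For $y\in X^A\cap X^+$, take $A$-invariants in the surjection $\fg\to X$ given by the orbit map. We find that $\fm\to X^A$ is onto. So all orbits in question are open. The rest follows because $X^A$ is irreducible and real varieties have finitely many components.
\end{proof}

\begin{lemma}\label{lem:unip}
Let a connected reductive group $L$ act linearly on $V$, and let $y$ have an open orbit. Let $\beta$ be a central cocharacter of $L_y^\circ$, and let $V_-$ be the sum of its negative weight spaces in $V$. For one of the two opposite unipotent radicals $U\subset L$ defined by $\beta$, the map $u\mapsto yu$ is an isomorphism $U\to y+V_-$.
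\end{lemma}
\begin{proof}
Choose $U$ so that it lowers weights in $V$; then $yU\subset y+V_-$. The orbit map identifies $V$ with $\operatorname{Lie}L/\operatorname{Lie}L_y$, and $\beta$ acts trivially on $\operatorname{Lie}L_y$. Hence $\dim U=\dim V_-$ and $U\cap L_y$ is trivial. Orbits of unipotent groups in affine varieties are closed, so $yU=y+V_-$.
\end{proof}

Let $\mathcal P(A)$ be the finite set of parabolic subgroups with Levi factor $M$ that are defined by generic elements of $\fa$. Their unipotent radicals lie in $G'_{\mathrm{der}}$. Finally put
\[ \sigma_A(g):=\inf\{\sigma(g'):g'\in M(\Q)A^\infty g\}. \]

\section{Desiderata}\label{sec:des}
From now on Hypotheses \ref{hyp:PVS} and \ref{hyp:phi} are in force.

\subsection{Truncation and weights}
Complete $\omega_1,\dots,\omega_r$ to a basis of $\mathbf X^*(G)\otimes\Q$ by characters $\chi_1,\dots,\chi_s$. Fix a strictly dominant $T_0\in\fa_0$ and numbers $T_1,\dots,T_s>0$. For $Q$ of type $\alpha$, put $T_Q:=T_\alpha:=\varpi_\alpha(T_0)$. For $t\geq1$, let $\mathbf 1_t$ be the characteristic function of the set of $g\in G(\Q)\bs G(\A)$ such that
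\[ \deg_Q(g)\le tT_Q\ \text{ for all maximal }Q,\qquad \bigl|\log|\chi_j(g)|\bigr|\le tT_j\ \text{ for all }j. \]

Let $\mathcal Q$ be the finite set of maximal parabolic subgroups containing $A_0$. Let $\mathfrak P\subset\fa_0$ be the polyhedron defined by
\begin{equation}\label{eq:poly}
\varpi_Q(Y)\le T_Q\quad(Q\in\mathcal Q),\qquad \pm\chi_j(Y)\le T_j\quad(1\le j\le s).
\end{equation}
Each inequality has an \emph{index}, namely the type of $Q$ or the number $j$. We assume that the parameters are \emph{generic} in the following sense. If $A\in\mathcal A$ and some inequalities with distinct indices are all equalities at a point of $\fa$, then their linear forms are independent on $\fa$. This excludes finitely many hyperplanes in the space of the parameters $(T_\alpha,T_j)$.

\begin{proposition}\label{prop:weight}
Let $A\in\mathcal A$ and $n:=\dim A$. There are a constant $c$ and a function
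\[ v_A(g,t)=\sum_{P\in\mathcal P(A)}p_P(g,t) \]
with the following properties.
\begin{enumerate}
\item[(i)] Each $p_P$ is a homogeneous polynomial of degree $n$ in $t$, the $\log|\chi_j(g)|$, and the $\deg_Q(g)$ with $Q\supset P$.
\item[(ii)] $\int_{\fa}\mathbf 1_t(e^Yg)\dd Y=v_A(g,t)$ whenever $t\ge c\,\sigma_A(g)$.
\item[(iii)] Both sides of \textup{(ii)} are left invariant under $M(\Q)A^\infty$, and are $O((t+\sigma_A(g))^n)$ for all $t\ge1$.
\end{enumerate}
\end{proposition}

The proof is given in \S\ref{sec:weights}. Property (ii) determines $v_A$, and $v_A=1$ if $A=1$.

\subsection{Statement of the main theorems}

\begin{definition}\label{def:zeta}
Let $A$ run over representatives in $\mathcal A$ of the $G(\Q)$-conjugacy classes. Let $n_A$ be the index of $M(\Q)$ in the normalizer of $A$ in $G(\Q)$. The \emph{zeta integral} is
\[ Z(\varphi,\xi,\lambda;t):=\sum_A\frac1{n_A}\int_{M(\Q)A^\infty\bs G(\A)}v_A(g,t)\,\varphi(g)|g|^{\lambda+\delta}\sum_{x\in X_A}\xi(xg)\dd g. \]
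The \emph{truncated integral} is
\[ Z^t(\varphi,\xi,\lambda):=\int_{G(\Q)\bs G(\A)}\mathbf 1_t(g)\varphi(g)|g|^\lambda\,\Theta_\xi(g)\dd g. \]
The integrals $\check Z$ and $\check Z^t$ on $\check X$ are defined with the same truncation, and with $-\delta$ in place of $\delta$.
\end{definition}

Thus $Z$ is a polynomial in $t$ of degree at most $n_X:=\max_x\dim A_x$. Analytic statements about $Z$ refer to each of its coefficients.

\begin{theorem}\label{thm:conv}
There is $\kappa$ such that $Z$ and $Z^t$ converge absolutely on
\[ \Omega:=\{\lambda:\Re\lambda_i>\kappa\text{ for all }i\}. \]
They are holomorphic there and bounded on vertical strips. As $t\to\infty$,
\[ Z^t(\varphi,\xi,\lambda)-Z(\varphi,\xi,\lambda;t)\longrightarrow0 \]
uniformly on vertical strips in $\Omega$. The same holds for $\check X$ on $-\Omega$.
\end{theorem}

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp:FM}. There is a nonzero polynomial $q_0(\lambda)$ such that, for every $\xi\in\Schw(X(\A))$, the functions $q_0Z$ and $q_0\check Z$ extend to entire functions of polynomial growth on vertical strips, and
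\[ Z(\varphi,\xi,\lambda;t)=\check Z(\varphi,\FF\xi,\lambda;t). \]
For $\varphi=1$ the hypothesis always holds, and we have the following.
\begin{enumerate}
\item[(i)] One can take $q_0(\lambda)=\prod_{j=-1}^{d-1}b(\lambda-\delta+j\theta)^{n_X+1}$. In particular, the poles lie on finitely many affine hyperplanes.
\item[(ii)] If $\xi=\xi_\infty\otimes\xi_{\mathrm{fin}}$ with $\xi_\infty\in C_c^\infty(X^+(\R))$, then $b(\lambda-\delta-\theta)^{n_X+1}Z$ is entire.
\end{enumerate}
\end{theorem}

The proofs of both theorems apply to any vector of $\pi$ in place of $\varphi$.

The next theorem is local. Put $\mathcal N_\pi:=\Hom_{G(\R)}(\pi,C^\infty(X^+(\R)))$, and define $\check{\mathcal N}_\pi\simeq\mathcal N_\pi$ likewise. For $\eta\in\mathcal N_\pi$, $v\in\pi$ and $\xi\in\Schw(X(\R))$, put
\[ Z_\lambda(\eta,v,\xi):=\int_{X^+(\R)}\eta(v)|f|^{\lambda-\delta}\xi\dd x. \]
Define $\check Z_\lambda$ in the same way with $|\check f|^{\lambda+\delta}$. These are the integrals of \cite{Li19}, with the half-densities trivialized.

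\begin{theorem}\label{thm:local}
Let $(G,\rho,X)$ satisfy Hypothesis \ref{hyp:PVS} over $\R$. Let $\pi$ be any SAF representation of $G(\R)$ with $\dim\mathcal N_\pi<\infty$. Then $Z_\lambda$ converges for $\Re\lambda\gg0$ and extends to a meromorphic family of continuous forms. There is a unique meromorphic family of linear maps $\gamma(\pi,\lambda):\check{\mathcal N}_\pi\to\mathcal N_\pi$ such that
\[ \check Z_\lambda(\check\eta,v,\FF\xi)=Z_\lambda(\gamma(\pi,\lambda)\check\eta,v,\xi). \]
\end{theorem}

\begin{corollary}\label{cor:dirichlet}
Assume Hypothesis \ref{hyp:FM} and that all $A_x$ are trivial. For $\xi_{\mathrm{fin}}\in\Schw(X(\A_{\mathrm{fin}}))$ there is a unique $\mathcal N_\pi$-valued Dirichlet series $L(\xi_{\mathrm{fin}},\lambda)$ such that
\[ Z(v,\xi_\infty\otimes\xi_{\mathrm{fin}},\lambda)=Z_\lambda(L(\xi_{\mathrm{fin}},\lambda),v,\xi_\infty),\qquad v\in\pi. \]
Its coefficients are linear combinations of periods over the groups $H_x^\circ$. It continues meromorphically, and its analogue $\check L$ on $\check X$ satisfies
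\[ L(\xi_{\mathrm{fin}},\lambda)=\gamma(\pi,\lambda)\,\check L(\FF\xi_{\mathrm{fin}},\lambda). \]
\end{corollary}

\subsection{Examples}

\begin{example}[Binary quadratic forms]
Let $G=\GL_2$ and $\varphi=1$. Then $A_x\ne1$ exactly when the discriminant of $x$ is a square. Let $A$ be the diagonal torus of $\SL_2$, and let $Q,\bar Q$ be the Borel subgroups containing it. The weight $v_A(g,t)$ is a constant times $2tT_\alpha-\deg_Q(g)-\deg_{\bar Q}(g)$. This is the type of correction found in \cite{Sh75,Yu92}. In the usual variable $s$, defined by $\lambda+\delta=s\theta$, Theorem \ref{thm:main}(ii) allows poles of order at most two at $s=1$ and $s=\frac32$.
\end{example}

\begin{example}[Pairs of $3\times3$ matrices]
Let $G=\GL_2\times\SL_3\times\SL_3$ act on $\Q^2\otimes\Q^3\otimes\Q^3$, and let $\varphi=1$. Here $H_x^\circ$ is the norm-one torus of an \'etale cubic algebra. So $\dim A_x$ is $0$, $1$ or $2$, and the theorems of \cite{SS74,Sa82} do not apply. The integral $Z$ is quadratic in $t$, and each of its three coefficients satisfies the functional equation. In the constant coefficient, the orbits attached to cubic fields are counted with the volumes of their tori.
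\end{example}

\begin{example}[Cusp forms]
Let $\varphi$ be cuspidal, and suppose that $A_G$ acts on $X$ with finite kernel. A central element fixing a point of $X^+$ acts trivially, so all $A_x$ are trivial and $Z$ is the integral \eqref{eq:classical}. If $X^+$ is real spherical, Theorem \ref{thm:main} and Corollary \ref{cor:dirichlet} apply. This covers the global counterparts of all the spaces in \cite{Li19}.
\end{example}

\section{Convergence}\label{sec:conv}

\subsection{The weights}\label{sec:weights}

\begin{proof}[Proof of Proposition \ref{prop:weight}]
Let $Y\in\mathfrak P$ be dominant. Modulo $\fa_G$, the vector $T_0-Y$ is a nonnegative combination of simple coroots. If $\varpi_\alpha(Y)=T_\alpha$, then $\check\alpha$ does not occur in it, so $\alpha(Y)\ge\alpha(T_0)$. With the description of the weights in \S\ref{sec:deg}, this gives
\begin{equation}\label{eq:facet}
\varpi_\alpha(Y)=T_\alpha\implies\alpha(Y)>0,\qquad
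\mu(Y)<T_\alpha\ \text{ for each weight }\mu\ne\varpi_\alpha\text{ of }V_\alpha.
\end{equation}
The polyhedron $\mathfrak P$ is stable under the Weyl group and compact modulo $\fa_G$. Hence there is $\epsilon>0$ such that, for $Y\in(1+\epsilon)\mathfrak P$, at most one weight $\mu$ of $V_\alpha$ has $\mu(Y)>T_\alpha-\epsilon$.

Let $\Pi(g,t)\subset\fa$ be defined by
\[ \varpi_Q(Y)+\deg_Q(g)\le tT_Q\quad(Q\in\mathcal Q),\qquad \bigl|\chi_j(Y)+\log|\chi_j(g)|\bigr|\le tT_j. \]
It contains the support of $Y\mapsto\mathbf 1_t(e^Yg)$, and lies in $(t+O(\sigma(g)))(\fa\cap\mathfrak P)$. The set $\fa\cap\mathfrak P$ is compact because the $\omega_i$ vanish on $\fa$. So the integral in (ii) is $O((t+\sigma(g))^n)$.

Now let $t\ge c\,\sigma(g)$ with $c$ large, and let $Y\in\Pi(g,t)$. Then $Y/t\in(1+\epsilon)\mathfrak P$. If $Q\notin\mathcal Q$ has type $\alpha$, then $v_Q$ is not an eigenvector of $A_0$. So it has a nonzero component of some weight $\mu$ with $\mu(Y)\le t(T_\alpha-\epsilon)$. By \eqref{eq:degbound}, $\deg_Q(e^Yg)\le tT_\alpha$. Thus $\mathbf 1_t(e^Yg)=1$, and the integral in (ii) equals $\operatorname{vol}\Pi(g,t)$.

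By \eqref{eq:facet}, the inequalities \eqref{eq:poly} that are equalities at a given point of $\mathfrak P$ have distinct indices. By genericity, their forms are independent on $\fa$ at each point of $\fa\cap\mathfrak P$. So $\fa\cap\mathfrak P$ is a simple polytope, and its small perturbation $t^{-1}\Pi(g,t)$ has the same combinatorial type. Each vertex $Y_i(g,t)$ of $\Pi(g,t)$ is a linear function of $t$ and of the quantities $\deg_Q(g)$, $\log|\chi_j(g)|$ that occur in its $n$ defining equations. Lawrence's formula \cite{La91} for simple polytopes gives
\[ \operatorname{vol}\Pi(g,t)=\sum_ic_i\,l(Y_i(g,t))^n, \]
where $l$ is a fixed generic linear form and $c_i$ depends only on $l$ and the normals at the vertex.

Let $Y_i$ be the corresponding vertex of $\fa\cap\mathfrak P$. If $Q$ occurs in its equations, then by \eqref{eq:facet} all roots in the unipotent radical of $Q$ are positive on $Y_i$. A generic element of $\fa$ close to $Y_i$ therefore defines a group $P\in\mathcal P(A)$ contained in all these $Q$. Grouping the terms by $P$ gives (i), and (ii) for $t\ge c\,\sigma(g)$.

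The integral is left invariant under $M(\Q)A^\infty$. So is $v_A$, being a polynomial in $t$ that equals the integral for large $t$. We may thus replace $\sigma$ by $\sigma_A$ in all the bounds, after enlarging $c$.
\end{proof}

\subsection{The basic estimate}

\begin{proposition}\label{prop:estimate}
There is $\kappa$ with the following property. For each compact set of $\mu\in\Lambda_\R$ with all $\mu_i>\kappa$, there is $B$ such that
\[ \int_{M(\Q)A^\infty\bs G(\A)}\nu(g)^{-B}\sigma_A(g)^j|g|^\mu\sum_{x\in X_A}\|xg\|^{-B}\dd g \]
is bounded on that set, for each $A\in\mathcal A$ and each $j\ge0$.
\end{proposition}
\begin{proof}
We use coordinates on $X$ adapted to the weights of $A_0$.

\emph{Step 1: descent to $M$.} Choose $P=MU\in\mathcal P(A)$, and write $g=muk$ with $k$ in a maximal compact subgroup. Then $\mathrm dg=\mathrm dm\,\mathrm du\,\mathrm dk$, $\nu(g)\asymp\nu(m)$ and $\sigma_A(g)\ll\sigma_A(m)\sigma(u)$.

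By Lemma \ref{lem:tori}, $A$ is central in $H_y^\circ$ for every $y\in X^A\cap X^+$. By Lemma \ref{lem:unip}, the map $(y,u)\mapsto(y,yu-y)$ is a bijective morphism from $(X^A\cap X^+)\times U$ to $(X^A\cap X^+)\times X_-$. Here $X_-$ is a sum of nontrivial weight spaces of $A$. Both varieties are smooth, so the map is an isomorphism. For adelic points this gives
\[ \|y\|\le\|yu\|,\qquad \|u\|\ll\bigl(\|yu\|\cdot\|f(y)^{-1}\|\bigr)^N. \]
For $y=xm$ with $x$ rational, the product formula gives $|f(y)|_\A=|m|^\theta$. Hence
\[ \|f(y)^{-1}\|=\|f(y)\|\cdot|m|^{-\theta}\ll\|y\|^d|m|^{-\theta}. \]
So a fixed power of $\|yu\|\,|m|^{-\theta}$ dominates $\|u\|$. For all large $B$ we obtain
\[ \int_{U(\A)}\|xmu\|^{-B}\sigma(u)^j\dd u\ll|m|^{-N\theta}\|xm\|^{-B/2}, \]
with $N$ independent of $B$ and $j$. After shifting $\mu$, it suffices to prove the proposition with $M(\A)$ in place of $G(\A)$.

\emph{Step 2: reduction to a piecewise linear inequality.} Apply \eqref{eq:siegel}. Sort the points $x\in X_A$ by the set $S$ of weights $w$ of $A_0$ in $X^A$ with $x_w\ne0$. Fix a set $S$ that occurs, and let $d_w$ be the dimension of the weight space $X_w$.

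For $z=a/e\in X_w(\Q)$ in lowest terms, $\|ze^Y\|\asymp\max(e,|a|\exp w(Y))$. For large $B$ it follows that
\[ \sum_{0\ne z\in X_w(\Q)}\|ze^Y\|^{-B}\ll\exp\bigl(d_ww(Y)_--\tfrac B2w(Y)_+\bigr). \]
The norm of a vector is at least the geometric mean of the norms of its components. Using also \eqref{eq:nu}, we bound the contribution of $S$ by
\[ \int_{\fa_0^{M,+}/\fa}(1+|Y|)^j\exp\Bigl(\ell(Y)-B'\Bigl(|Y''|+\sum_{w\in S}w(Y)_+\Bigr)\Bigr)\dd Y, \]
where $|Y|$ is a norm on $\fa_0/\fa$, $B'\to\infty$ with $B$, and
\[ \ell(Y):=\mu(Y)-\Sigma_M(Y)+\sum_{w\in S}d_ww(Y)_-. \]
The coefficient of $B'$ vanishes exactly on the rational polyhedral cone
\[ \mathcal C:=\{Y\in\fa_0^{M,+}\cap\fa':w(Y)\le0\text{ for all }w\in S\}/\fa. \]
By homogeneity and compactness, it suffices to show that $\ell<0$ on $\mathcal C\smallsetminus\{0\}$ when all $\mu_i$ are large.

Take $x\in X_A$ with weight set $S$. Some monomial of $f_i$ is nonzero at $x$, so $\omega_i$ is a sum of elements of $S$. Thus all $\omega_i$ are $\le0$ on $\mathcal C$. By compactness again, it suffices to show that $\ell<0$ on the nonzero points of the face $\theta=0$ of $\mathcal C$, where $\mu$ vanishes. Since $\ell$ is linear on $\mathcal C$, we need only consider rational points.

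\emph{Step 3: the face $\theta=0$.} Let $\beta$ be a cocharacter of $A_0\cap G'$ representing a point of this face, with $\ell(\beta)\ge0$. We must show that $\beta\in\fa$. The limit $x_0:=\lim_{a\to+\infty}xe^{a\beta}$ exists in $X^A(\Q)$, and $f(x_0)=f(x)\ne0$. Its stabilizer $L$ in $M$ is the centralizer of $A$ in $H_{x_0}$. So $L$ is reductive, and it contains the image of $\beta$.

We have $X^A\simeq\fm/\operatorname{Lie}L$, and the weights of $\beta$ on both Lie algebras are symmetric about $0$. As $\beta$ is dominant for $M$,
\[ \ell(\beta)\le-\Sigma_M(\beta)+\sum_{\text{all }w}d_ww(\beta)_-
=-\bigl(\text{sum of the positive weights of }\beta\text{ on }\operatorname{Lie}L\bigr). \]
Hence $\beta$ is central in $L^\circ$. By Lemma \ref{lem:unip} for $(M,X^A,x_0)$, we have $x\in x_0M(\Q)$. Therefore $A_{x_0}=A$, and $L^\circ=H_{x_0}^\circ$. So $\beta$ is a central cocharacter of $H_{x_0}^\circ$ with image in $G'$. It thus factors through $A_{x_0}=A$.
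\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Every split torus is conjugate under $G(\Q)$ into $A_0$, and $A_{x\gamma}=\gamma^{-1}A_x\gamma$. Hence
\[ \Theta_\xi(g)=\sum_A\frac1{n_A}\sum_{\gamma\in M(\Q)\bs G(\Q)}|g|^\delta\sum_{x\in X_A}\xi(x\gamma g). \]
Unfold $Z^t$, and integrate first over $A^\infty$. The result is the expression defining $Z$, with $\int_\fa\mathbf 1_t(e^Yg)\dd Y$ in place of $v_A(g,t)$.

Lemma \ref{lem:decay} and Propositions \ref{prop:weight} and \ref{prop:estimate} give absolute convergence, holomorphy and boundedness on vertical strips. The two weights differ only where $t<c\,\sigma_A(g)$, and there both are $O(\sigma_A(g)^{\dim A})$. Dominated convergence gives the limit. The case of $\check X$ is the same.
\end{proof}

\section{Invariant differential operators}\label{sec:diff}

\subsection{Capelli operators}
In this subsection the triplet need only be defined over $\R$. Let $\mathcal D$ be the algebra of $G(\R)$-invariant differential operators on $X^+(\R)$.

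By a \emph{Capelli operator} we mean a product $D$, in any order, of $m$ factors $f$ and $m$ factors $\check f(\partial)$, where $m\geq1$. It commutes with $G(\R)$. The operator $\FF D\FF^{-1}$ is a nonzero multiple of a Capelli operator on $\check X$. Let ${}^{\mathrm t}D$ be the transpose of $D$, and put
\[ D_\lambda:=|f|^{\delta-\lambda}\circ{}^{\mathrm t}D\circ|f|^{\lambda-\delta}. \]

\begin{lemma}\label{lem:symbol}
$D_\lambda$ is a polynomial in $\lambda$ with coefficients in $\mathcal D$. For any finite-dimensional $\mathcal D$-module $W$, the polynomial $q(\lambda,z):=\det(z-D_\lambda\mid W)$ satisfies $q(\lambda,0)\not\equiv0$.
\end{lemma}
\begin{proof}
By the Leibniz rule, $D_\lambda$ is a polynomial in $\lambda$ of degree at most $md$. It is invariant for each $\lambda$, so its coefficients are invariant. Its homogeneous part of degree $md$ is multiplication by the principal symbol of ${}^{\mathrm t}D$ evaluated at $\sum\lambda_i\,\mathrm df_i/f_i$. By \eqref{eq:b0}, this is the scalar $\pm b_0(\lambda)^m$. So the top homogeneous part of $q(\lambda,0)$ is $\pm b_0(\lambda)^{m\dim W}\ne0$.
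\end{proof}

Call a smooth function $w$ on $X^+(\R)$ \emph{moderate} if each of its partial derivatives is bounded by a power of $1+|y|+|f(y)|^{-1}$.

\begin{lemma}\label{lem:parts}
Let $w$ be a smooth function on $X^+(\R)$. Suppose that for each $x\in X^+(\R)$, the function $g\mapsto w(xg)$ and each of its right derivatives is bounded by a power of $\|g\|$. Then $w$ is moderate, and for $\Re\lambda\gg0$ and $\xi\in\Schw(X(\R))$,
\[ \int w\,|f|^{\lambda-\delta}\,D\xi\dd x=\int(D_\lambda w)\,|f|^{\lambda-\delta}\,\xi\dd x. \]
\end{lemma}
\begin{proof}
The function $y\mapsto\min\{\|g\|:xg=y\}$ is semialgebraic and locally bounded on the orbit $xG(\R)$, which is closed in the affine variety $X^+(\R)$. So it is bounded by a power of $1+|y|+|f(y)|^{-1}$. The vector fields coming from $\fg$ generate all algebraic vector fields on $X^+$ over $\R[X][f^{-1}]$. Hence $w$ is moderate.

For $\Re\lambda\gg0$, the extension of $w|f|^{\lambda-\delta}$ by zero is of class $C^{md}$ on $X(\R)$, with derivatives of polynomial growth. We may then integrate by parts.
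\end{proof}

\subsection{Weighted periods}
We let Capelli operators act on the Archimedean component of $\xi\in\Schw(X(\A))$.

\begin{proposition}\label{prop:annihilate}
Assume Hypothesis \ref{hyp:FM}, and let $D$ be a Capelli operator. There is a polynomial $q(\lambda,z)$ with $q(\lambda,0)\not\equiv0$ such that
\[ Z(\varphi,q(\lambda,D)\xi,\lambda;t)=0 \]
for all $\xi$ and all $\Re\lambda\gg0$. If $\varphi=1$, one can take $q=(z-D_\lambda1)^{n_X+1}$.
\end{proposition}
\begin{proof}
Fix $A\in\mathcal A$, and put $n:=\dim A$. In Steps 1 and 2, Lie algebras are those of the groups of real points.

\emph{Step 1: a finite-dimensional $\mathcal D$-module.} For $P=MU\in\mathcal P(A)$, let $E_P$ be the space of functions on $G(\R)$ that are polynomials of degree at most $n$ in the $\log|\chi_j|$ and the $\deg_Q$ with $Q\supset P$. It is finite-dimensional and stable under left translation by $P(\R)$. The group $U(\R)$ acts trivially, and $\fm$ lowers the degree. Consider the map
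\[ \Phi_P:E_P\otimes\pi^\vee\to C^\infty(G(\R)),\qquad e\otimes l\longmapsto\bigl[g\mapsto e(g)\,l(\pi(g)\varphi)\bigr]. \]
It is equivariant for left translation by $M(\R)$. Its image consists of left $U(\R)$-invariant functions, since $U\subset G'_{\mathrm{der}}$.

Let $x\in X^A(\R)\cap X^+$. Put $H:=H_x^\circ\subset M$ and $\fh:=\fh_x$. Let $I_P\subset E_P\otimes\pi^\vee$ be the subspace killed by all products of $n+1$ elements of $\fh$.

We claim that $I_P$ is finite-dimensional. The $\fh$-module $V:=E_P\otimes\pi^\vee$ has a finite filtration with quotients isomorphic to $\pi^\vee$. So $V^{\fh}$ is finite-dimensional by Hypothesis \ref{hyp:FM}. Let $V_j$ be the subspace killed by all products of $j$ elements of $\fh$. Then $V_{j+1}/V^{\fh}$ embeds in $\Hom(\fh,V_j)$, and the claim follows by induction.

Let $W_x$ be the space of left $H(\R)$-invariant functions in $\sum_P\Phi_P(I_P)$. Since $H$ is reductive, every invariant differential operator on $H(\R)\bs G(\R)$ is the left action of some $R\in U(\fg)^{\fh}$ \cite[Chapter II, Theorem 4.6]{He84}. Such an $R$ commutes with $\fa$. By the Poincar\'e--Birkhoff--Witt theorem,
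\[ R\in R_P+U(\fg)\fu,\qquad R_P\in U(\fm)^{\fh}, \]
where $\fu$ is the nilradical of $P$. Thus $R\circ\Phi_P=\Phi_P\circ R_P$, and $R_P$ preserves $I_P$. So $W_x$ is stable under invariant differential operators. If $\varphi=1$, then $R-R1$ lowers the degree on each $E_P$. In that case $(R-R1)^{n+1}$ kills $W_x$.

Push $W_x$ forward along the finite covering $H(\R)\bs G(\R)\to xG(\R)$, and extend by zero to $X^+(\R)$. The resulting space depends only on the $M(\R)$-orbit of $x$. By Lemma \ref{lem:tori}, the sum $W$ of these spaces over all $A$ and $x$ is a finite-dimensional $\mathcal D$-module. Its elements satisfy the hypothesis of Lemma \ref{lem:parts}, because $\pi$ has moderate growth.

Take $q$ as in Lemma \ref{lem:symbol}, or $q=(z-D_\lambda1)^{n_X+1}$ if $\varphi=1$. In the second case $D_\lambda1\not\equiv0$, by Lemma \ref{lem:symbol} for the module of constants. In both cases $q(\lambda,D_\lambda)$ kills $W$. So for $\Re\lambda\gg0$,
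\begin{equation}\label{eq:kill}
\int w\,|f|^{\lambda-\delta}\,q(\lambda,D)\xi_\infty\dd x=0,\qquad w\in W,\ \xi_\infty\in\Schw(X(\R)).
\end{equation}

\emph{Step 2: the weighted periods lie in $W_x$.} Let $x\in X_A$ and $H=H_x^\circ$. Put
\[ w_x(g):=\int_{H(\Q)A^\infty\bs H(\A)}v_A(hg,t)\,\varphi(hg)\dd h. \]
For fixed $g$ we have $\nu(hg)\asymp\nu(h)$ and $\sigma_A(hg)\asymp\sigma_A(h)$. So Proposition \ref{prop:estimate} and Fubini's theorem show that $\nu^{-B}\sigma_A^n$ is integrable over $H(\Q)A^\infty\bs H(\A)$ for large $B$.

Let $\log_M:M(\A)\to\fa_M$ be the Harish-Chandra homomorphism, and fix a complement $\fa^\perp$ of $\fa$ in $\fa_M$. Put $H^\flat:=H(\A)\cap\log_M^{-1}(\fa^\perp)$. Then $H(\A)=A^\infty\times H^\flat$, and $|\log_M(h)|\ll\sigma_A(h)$ on $H^\flat$.

Fix $g_{\mathrm{fin}}\in G(\A_{\mathrm{fin}})$ and $t$. For $g\in G(\R)$ and $v\in\pi$, put
\[ \tau_P(g,v):=\int_{H(\Q)\bs H^\flat}p_P(hgg_{\mathrm{fin}},t)\,v(hg_{\mathrm{fin}})\dd h. \]
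By Proposition \ref{prop:weight}(i), $g\mapsto p_P(hgg_{\mathrm{fin}},t)$ is an element of $E_P$ whose coordinates are polynomials of degree at most $n$ in $\log_M(h)$. By Lemma \ref{lem:decay}, $\tau_P$ is therefore an element of $E_P\otimes\pi^\vee$.

It is invariant under $H(\R)\cap H^\flat$, by a change of variable. The remaining direction $\fa\subset\fh$ is central, acts trivially on $\pi$ and lowers the degree on $E_P$. Hence $\tau_P\in I_P$. The function $g\mapsto w_x(gg_{\mathrm{fin}})$ equals $\sum_P\Phi_P(\tau_P)$ and is left $H(\R)$-invariant. So it lies in $W_x$.

\emph{Step 3: unfolding.} Let $\xi=\xi_\infty\otimes\xi_{\mathrm{fin}}$. Up to positive constants, the term of $Z$ indexed by $A$ is a sum over $x\in X_A/M(\Q)$ of the absolutely convergent integrals
\begin{equation}\label{eq:unfold}
\int_{H(\A_{\mathrm{fin}})\bs G(\A_{\mathrm{fin}})}|g_{\mathrm{fin}}|^{\lambda+\delta}\xi_{\mathrm{fin}}(xg_{\mathrm{fin}})
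\int_{H(\R)\bs G(\R)}w_x(gg_{\mathrm{fin}})|g|^{\lambda+\delta}\xi_\infty(xg)\dd g\dd g_{\mathrm{fin}}.
\end{equation}
The measure $|f|^{-2\delta}\mathrm dx$ on $X^+(\R)$ is invariant. By Step 2, the inner integral is therefore
\[ |f|^{-\lambda-\delta}(x)\int w\,|f|^{\lambda-\delta}\xi_\infty\dd x \]
for some $w\in W$ independent of $\lambda$ and $\xi_\infty$. By \eqref{eq:kill}, it vanishes when $\xi_\infty$ is replaced by $q(\lambda,D)\xi_\infty$.
\end{proof}

\section{Functional equation}\label{sec:FE}

\subsection{Test functions vanishing on the boundary}
Call $\xi\in\Schw(X(\A))$ \emph{regular} if $\xi$ vanishes on $\partial X(\R)\times X(\A_{\mathrm{fin}})$ and $\FF\xi$ vanishes on $\partial\check X(\R)\times\check X(\A_{\mathrm{fin}})$.

\begin{proposition}\label{prop:regular}
If $\xi$ is regular, then $Z(\varphi,\xi,\lambda;t)$ and $\check Z(\varphi,\FF\xi,\lambda;t)$ extend to the same entire function of $\lambda$, bounded on vertical strips.
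\end{proposition}
\begin{proof}
Apply the Poisson formula to $g\xi$. The boundary points contribute nothing on either side, so $\Theta_\xi=\check\Theta_{\FF\xi}$. Thus $Z^t(\varphi,\xi,\lambda)$ and $\check Z^t(\varphi,\FF\xi,\lambda)$ are the same integral $J^t(\lambda)$. It converges absolutely on $\Omega$ and on $-\Omega$. Since
\[ |g|^\mu\le|g|^{\mu+a\theta}+|g|^{\mu-a\theta}\qquad(\mu\in\Lambda_\R,\ a>0), \]
it converges everywhere. So $J^t$ is entire and bounded on vertical strips.

We continue the coefficients of $t^j$ by descending induction on $j\le n_X$. Suppose that for each $i>j$ we have an entire function $z_i$, bounded on vertical strips, which is the coefficient of $t^i$ in $Z$ on $\Omega$ and in $\check Z$ on $-\Omega$. Put
\[ F_t(\lambda):=t^{-j}\Bigl(J^t(\lambda)-\sum_{i>j}z_i(\lambda)t^i\Bigr). \]
This function is entire and bounded on vertical strips. By Theorem \ref{thm:conv}, as $t\to\infty$ it converges uniformly on vertical strips in $\Omega$ to the coefficient of $t^j$ in $Z$. On $-\Omega$ it converges in the same way to the coefficient of $t^j$ in $\check Z$.

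Let $\mathcal V$ be any vertical strip. Choose $a$ with $\mathcal V\pm a\theta\subset\pm\Omega$. The three-lines theorem, applied on the lines $\lambda+\CC\theta$, gives
\[ \sup_{\mathcal V}|F_t-F_{t'}|\le\max_\pm\ \sup_{\mathcal V\pm a\theta}|F_t-F_{t'}|. \]
So $F_t$ converges uniformly on $\mathcal V$. Its limit is the required function $z_j$.
\end{proof}

\subsection{Proof of the global functional equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the Capelli operator
\[ C:=\check f(\partial)\circ f^{d+1}\circ\check f(\partial)^d. \]
Since $\check f(\partial)$ has order $d$, the function $C\xi$ is divisible by $f$ at the real place. Its Fourier transform is divisible by $\check f$. Thus $C\xi$ is regular for every $\xi$.

Apply Proposition \ref{prop:annihilate} to $C$ on $X$, and to $\FF C\FF^{-1}$ on $\check X$. Write the product of the two polynomials as
\[ q_0(\lambda)-z\,q_1(\lambda,z),\qquad q_0\ne0. \]
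For $\Re\lambda\gg0$ and $-\Re\lambda\gg0$ respectively, we get
\begin{align*}
q_0(\lambda)\,Z(\varphi,\xi,\lambda;t)&=Z\bigl(\varphi,Cq_1(\lambda,C)\xi,\lambda;t\bigr),\\
q_0(\lambda)\,\check Z(\varphi,\FF\xi,\lambda;t)&=\check Z\bigl(\varphi,\FF Cq_1(\lambda,C)\xi,\lambda;t\bigr).
\end{align*}
The function $Cq_1(\lambda,C)\xi$ is a finite linear combination of the regular functions $C^k\xi$, $k\ge1$, with coefficients polynomial in $\lambda$. By Proposition \ref{prop:regular}, the two right-hand sides extend to the same entire function, of polynomial growth on vertical strips. This proves the continuation and the functional equation.

Let $\varphi=1$. The definition of the $b$-function gives
\[ C_\lambda1=\pm\prod_{j=-1}^{d-1}b(\lambda-\delta+j\theta). \]
Repeat the argument on $X$ alone, with the polynomial $(z-C_\lambda1)^{n_X+1}$. It shows that $(C_\lambda1)^{n_X+1}Z$ is entire and of polynomial growth on vertical strips. With the functional equation, this gives (i).

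For (ii), use $D:=\check f(\partial)\circ f$ instead of $C$. If $\xi_\infty\in C_c^\infty(X^+(\R))$, then $D^k\xi$ is regular for all $k\ge1$. Moreover $D_\lambda1=\pm b(\lambda-\delta-\theta)$.
\end{proof}

\subsection{Proof of the local functional equation}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The space $\mathcal N_\pi$ is a finite-dimensional $\mathcal D$-module. Since $\pi$ has moderate growth, $|\eta(v)(xg)|\le\|g\|^Np(v)$ for a continuous seminorm $p$. So Lemma \ref{lem:parts} applies to $\eta(v)$, with bounds continuous in $v$. Hence $Z_\lambda$ converges and is continuous in $(v,\xi)$ on a tube $\Omega$ as before. For $D=f^m\check f(\partial)^m$ and $\Re\lambda\gg0$,
\begin{equation}\label{eq:localshift}
Z_\lambda(D_\lambda\eta,v,\xi)=Z_\lambda(\eta,v,D\xi)=\int\eta(v)\,|f|^{\lambda-\delta}f^m\cdot\check f(\partial)^m\xi\dd x.
\end{equation}
The last integral converges on $\Omega-m\theta$. By Lemma \ref{lem:symbol}, $D_\lambda^{-1}$ acts on $\mathcal N_\pi$ by a rational function of $\lambda$. As $m$ is arbitrary, $Z_\lambda$ continues meromorphically to $\Lambda_\CC$. Off its poles, it is bounded locally uniformly in $\lambda$ by fixed seminorms of $v$ and $\xi$. The same holds for $\check Z_\lambda$.

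Fix $\check\eta$, and $\lambda$ off the poles. The forms $Z_\lambda(\eta,v,\xi)$ and $\check Z_\lambda(\check\eta,v,\FF\xi)$ are both multiplied by $|g|^{-\lambda}$ when $(v,\xi)$ is replaced by $(gv,g\xi)$. Restrict the second form to $\xi\in C_c^\infty(X^+(\R))$ and divide by $|f|^{\lambda-\delta}$. We obtain a continuous equivariant map from $\pi$ to distributions on $X^+(\R)$.

By the Dixmier--Malliavin theorem, $\pi$ is spanned by the vectors $\pi(\Xi)v$ with $\Xi\in C_c^\infty(G(\R))$. Since all orbits in $X^+(\R)$ are open, the map takes values in smooth functions. By the closed graph theorem it is an element $\gamma(\pi,\lambda)\check\eta$ of $\mathcal N_\pi$. It is the unique element for which
\[ \Delta_\lambda(v,\xi):=\check Z_\lambda(\check\eta,v,\FF\xi)-Z_\lambda(\gamma(\pi,\lambda)\check\eta,v,\xi) \]
vanishes for all $v$ and all $\xi\in C_c^\infty(X^+(\R))$.

Near any $\lambda_0$, finitely many functionals $Z_\lambda(\cdot,v_i,\xi_i)$ with $\xi_i\in C_c^\infty(X^+(\R))$ form a basis of the dual of $\mathcal N_\pi$. This basis is holomorphic in $\lambda$. Hence $\gamma(\pi,\lambda)$ is meromorphic.

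Let $\lambda$ range over a small ball away from all poles. The tempered distributions $\Delta_\lambda(v,\cdot)$ are supported on $\partial X(\R)$ and have bounded order. So they vanish on $f^m\Schw(X(\R))$ for some $m$ \cite[Theorem 2.3.3]{Hor}. Thus $\Delta_\lambda(v,D\xi)=0$ for $D=f^m\check f(\partial)^m$.

On the other hand, apply Lemma \ref{lem:symbol}, the integration by parts in \eqref{eq:localshift} and the Cayley--Hamilton theorem on $X$ and on $\check X$. Each of the two terms of $\Delta_\lambda$ is killed by a polynomial in $D$ whose constant term is a nonzero polynomial in $\lambda$. The product $q(\lambda,D)$ of the two kills $\Delta_\lambda$. Therefore
\[ 0=\Delta_\lambda(v,q(\lambda,D)\xi)=q(\lambda,0)\,\Delta_\lambda(v,\xi). \]
So $\Delta_\lambda=0$ on the ball, and then everywhere by meromorphy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dirichlet}]
Here $v_A=1$. With $v\in\pi$ in place of $\varphi$, the function $w_x$ in \eqref{eq:unfold} is the period of the translates of $v$ over $H_x^\circ$. Its pushforward to $X^+(\R)$ is $\eta(v)$, for an element $\eta\in\mathcal N_\pi$ depending on $x$ and $g_{\mathrm{fin}}$.

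By the product formula, the remaining dependence on $\lambda$ is through $\prod_ia_i^{-\lambda_i}$, where $a_i^{-1}$ is the absolute value of the finite idele $f_i(xg_{\mathrm{fin}})$. On the support of $\xi_{\mathrm{fin}}$, the $a_i$ are positive rational numbers with bounded denominators. So \eqref{eq:unfold} defines the Dirichlet series $L$.

Test against the bases $Z_\lambda(\cdot,v_i,\xi_i)$ of the preceding proof. This shows that $L$ is unique, that it converges absolutely by Theorem \ref{thm:conv}, and that it is meromorphic by Theorem \ref{thm:main}. Finally, Theorems \ref{thm:main} and \ref{thm:local} give
\[ Z_\lambda(L,v,\xi_\infty)=\check Z_\lambda(\check L,v,\FF\xi_\infty)=Z_\lambda(\gamma(\pi,\lambda)\check L,v,\xi_\infty) \]
for all $v$ and $\xi_\infty$. Hence $L=\gamma(\pi,\lambda)\check L$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar78} J.\ Arthur. A trace formula for reductive groups I. \emph{Duke Math.\ J.} 45 (1978).
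\bibitem{BK14} J.\ Bernstein and B.\ Kr\"otz. Smooth Fr\'echet globalizations of Harish-Chandra modules. \emph{Israel J.\ Math.} 199 (2014).
\bibitem{FL24} T.\ Finis and E.\ Lapid. On the convergence of zeta functions of prehomogeneous vector spaces. arXiv:2405.04153.
\bibitem{He84} S.\ Helgason. \emph{Groups and Geometric Analysis}. Academic Press, 1984.
\bibitem{Ho14} W.\ Hoffmann. The trace formula and prehomogeneous vector spaces. arXiv:1412.8673.
\bibitem{Hor} L.\ H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.
\bibitem{Ki03} T.\ Kimura. \emph{Introduction to Prehomogeneous Vector Spaces}. Amer.\ Math.\ Soc., 2003.
\bibitem{KO13} T.\ Kobayashi and T.\ Oshima. Finite multiplicity theorems for induction and restriction. \emph{Adv.\ Math.} 248 (2013).
\bibitem{La91} J.\ Lawrence. Polytope volume computation. \emph{Math.\ Comp.} 57 (1991).
\bibitem{LT26} E.\ H.\ Lee and R.\ Takloo-Bighash. Automorphic form twisted Shintani zeta functions over number fields II: Eisenstein series. arXiv:2611.36525.
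\bibitem{Le01} J.\ Levy. A truncated integral of the Poisson summation formula. \emph{Canad.\ J.\ Math.} 53 (2001).
\bibitem{LiLNM} W.-W.\ Li. \emph{Zeta Integrals, Schwartz Spaces and Local Functional Equations}. Lecture Notes in Math.\ 2228, Springer, 2018.
\bibitem{Li19} W.-W.\ Li. Generalized zeta integrals on certain real prehomogeneous vector spaces. arXiv:1912.00809.
\bibitem{Li20} W.-W.\ Li. Variations on themes of Sato. arXiv:2004.12851.
\bibitem{MW95} C.\ M{\oe}glin and J.-L.\ Waldspurger. \emph{Spectral Decomposition and Eisenstein Series}. Cambridge Univ.\ Press, 1995.
\bibitem{Sai03} H.\ Saito. Convergence of the zeta functions of prehomogeneous vector spaces. \emph{Nagoya Math.\ J.} 170 (2003).
\bibitem{Sak12} Y.\ Sakellaridis. Spherical varieties and integral representations of $L$-functions. \emph{Algebra Number Theory} 6 (2012).
\bibitem{Sak16} Y.\ Sakellaridis. The Schwartz space of a smooth semi-algebraic stack. \emph{Selecta Math.} 22 (2016).
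\bibitem{Sa82} F.\ Sato. Zeta functions in several variables associated with prehomogeneous vector spaces I. \emph{T\^ohoku Math.\ J.} 34 (1982).
\bibitem{Sa94} F.\ Sato. Zeta functions of prehomogeneous vector spaces with coefficients related to periods of automorphic forms. \emph{Proc.\ Indian Acad.\ Sci.\ Math.\ Sci.} 104 (1994).
\bibitem{Sa06} F.\ Sato. Zeta functions of $(\SL_2\times\SL_2\times\GL_2,\mathrm M_2\oplus\mathrm M_2)$ associated with a pair of Maass cusp forms. \emph{Comment.\ Math.\ Univ.\ St.\ Pauli} 55 (2006).
\bibitem{Sa90} M.\ Sato. Theory of prehomogeneous vector spaces (algebraic part). Notes by T.\ Shintani, translated by M.\ Muro. \emph{Nagoya Math.\ J.} 120 (1990).
\bibitem{SS74} M.\ Sato and T.\ Shintani. On zeta functions associated with prehomogeneous vector spaces. \emph{Ann.\ of Math.} 100 (1974).
\bibitem{Sh75} T.\ Shintani. On zeta-functions associated with the vector space of quadratic forms. \emph{J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA} 22 (1975).
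\bibitem{SW20} M.\ Suzuki and S.\ Wakatsuki. Zeta functions and nonvanishing theorems for toric periods on $\GL_2$. arXiv:2005.02017.
\bibitem{Yu92} A.\ Yukie. On the Shintani zeta function for the space of binary quadratic forms. \emph{Math.\ Ann.} 292 (1992).
\bibitem{Yu02} A.\ Yukie. On the Shintani zeta function for the space of pairs of binary Hermitian forms. arXiv:math/9602215.
\bibitem{Zy22} M.\ Zydor. Periods of automorphic forms over reductive subgroups. \emph{Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.} 55 (2022).
\end{thebibliography}

\end{document}
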